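# Long progressions of primes and norms, and power savings for linear equations in primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the primes, and the values of any norm form, contain a $k$-term arithmetic progression below $\exp\exp(O(k^2\log k))$. We obtain a power-saving asymptotic for $k$-term progressions weighted by the number of representations as a sum of two squares. We also show that any zero-free half-plane for Dirichlet $L$-functions gives a power saving in the Green–Tao–Ziegler theorem. All three results follow from one theorem: the Gowers norms of a sum of Type I and Type II convolutions are controlled, with polynomial bounds, by its bias on arithmetic progressions. The proof uses neither Szemerédi's theorem nor nilsequences.

## 1. Introduction

A *norm form* is an integer-valued form $c\,\mathrm N_{\mathbb K/\mathbb Q}(x_1\omega_1+\dots+x_n\omega_n)$, where $c\in\mathbb Q^\times$ and the $\omega_i$ are a basis of a number field $\mathbb K$. Irreducible integral binary quadratic forms are examples.

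Elsholtz and Frei [EF] proved that a progression of values with common difference $g$ has length $O(\log 2g)$. They also deduced from the Green–Tao theorem [GT1] that arbitrarily long progressions occur, with no bound on their size. For the primes, the best explicit bound I know for the first $k$-term progression is a tower of exponentials of height seven, due to Green and Tao [GT2]. We reduce the height to two.

**Theorem 1.** *Let $k\ge3$.*

1. *There is a nonconstant $k$-term progression of primes below $\exp(k^{Ck^2})$, where $C$ is absolute.*
2. *Every norm form represents a nonconstant $k$-term progression of integers of absolute value below $\exp(k^{Ck^2})$, where $C$ depends only on the form.*

So in both cases the longest progression up to $X$ has length $\gg(\log\log X/\log\log\log X)^{1/2}$. The upper bound remains $O(\log X)$.

Green, Tao and Ziegler [GT3, GT4, GTZ] proved the asymptotic formula for linear equations in primes, and Tao and Teräväinen [TT] made it quantitative. The best bounds rest on the quasipolynomial inverse theorem of Leng, Sah and Sawhney [LSS]. They save any power of $\log X$, or $\exp(-(\log X)^c)$ after a Siegel correction ([Le], [MTW]; see [Te]). Because of the losses in the inverse theorem, this route does not give a power saving even under GRH. Consider the following hypothesis.

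**(Z)** There is $\theta\in[1/2,1)$ such that no Dirichlet $L$-function has a zero with real part greater than $\theta$.

The recent preprint [O] states (Z) as a theorem, with $\theta=7/8$. I have not checked its proof, so I keep (Z) as a hypothesis. It is used only in Theorem 2.

**Theorem 2.** *Assume (Z). Let $\psi_1,\dots,\psi_t:\mathbb Z^d\to\mathbb Z$, $t\geq 2$, be affine forms with pairwise linearly independent linear parts. Suppose that their linear coefficients are bounded by $B$ and their constant terms by $BX$. Let $\Omega\subset[-X,X]^d$ be a convex set on which all $\psi_i$ are positive. Then, for some $c=c(d,t,\theta)>0$,*
$$\sum_{\mathbf n\in\Omega\cap\mathbb Z^d}\prod_{i=1}^t\Lambda(\psi_i(\mathbf n))=\operatorname{vol}(\Omega)\prod_p\beta_p+O_{d,t,B,\theta}(X^{d-c}),$$
*where $\beta_p=\mathbb E_{\mathbf n\bmod p}\prod_i\frac p{p-1}1_{p\nmid\psi_i(\mathbf n)}$. Moreover, for each $s\ge2$ there is $c>0$ with $\|\mu\|_{U^s[X]}\ll X^{-c}$.*

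For quadratic forms no hypothesis is needed. Let $\chi$ be a real nonprincipal character and put $r=1*\chi$. When $\chi$ is the character of a quadratic field, $r(n)$ counts the ideals of norm $n$. In particular, for the character modulo 4, $4r(n)$ counts the representations $n=x^2+y^2$.

**Theorem 3.** *For every $k\ge 3$ there are constants $C_{k,\chi}$ and $c=c(k)>0$ such that*
$$\sum_{\substack{n,d\ge1\\ n+(k-1)d\le X}}r(n)r(n+d)\cdots r(n+(k-1)d)=C_{k,\chi}X^2+O_{k,\chi}(X^{2-c}).$$

Matthiesen [Mat] proved such formulae for all $k$ with error $o(X^2)$. For four sums of two squares, Heath-Brown [HB] and de la Bretèche and Browning [BB] saved a small power of $\log X$.

**Method.** Heuristically, dilation by $m$ multiplies a frequency of degree $t$ by $m^t$. A large Type II sum says that many dilates of a function have the same frequency, so that frequency should be trivial. We make this precise using the Cauchy–Schwarz inequality and linear Fourier analysis. The main difficulty is that the multiples of $m$ form a very sparse set, and Lemma 6 is the new tool that handles this.

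Frantzikinakis and Host [FH] proved a qualitative analogue of our Theorem 4 for bounded multiplicative functions, using nilsequences. We borrow degree lowering from Peluse and Prendiville [PP], and the insertion of a dual function into a Gowers inner product from [PP] and [Man]. Our test functions come from the cylinder intersections of [BNS], whose closure under products is also exploited in [CFZ].

## 2. The main theorem

Write $[X]=\{1,\dots,\lfloor X\rfloor\}$ and $e(x)=e^{2\pi ix}$. Let $\|x\|$ be the distance from $x$ to $\mathbb Z$, and let $m\sim M$ mean $M<m\le2M$. A box is a product of intervals. With $\mathcal C$ denoting conjugation and $h=(h_1,\dots,h_t)$, put
$$\Delta_hf(x)=\prod_{\omega\in\{0,1\}^t}\mathcal C^{|\omega|}f(x+\omega\cdot h).$$
On a finite abelian group, $\|f\|_{U^t}^{2^t}=\mathbb E_{x,h}\Delta_hf(x)$.

Throughout, $s\ge2$ is an integer, $\eta=2^{-s-3}$ and $0<\delta\le1/2$. In Sections 2–5 implied constants are absolute unless stated otherwise.

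**Star convention.** Each $*$ denotes an exponent $s^{Cs}$, where the absolute constant $C$ may change between occurrences. In a hypothesis, $C$ is taken sufficiently large. Factors $\exp(s^{O(s)})$ can be absorbed into $\delta^{-*}$.

For an abelian group $\Gamma$, let $\mathcal D_t(\Gamma)$ be the set of $F:\Gamma\to\mathbb C$ that can be written as
$$F(y_1+\dots+y_t)=\mathbb E\prod_{i=1}^tu_i(y_1,\dots,y_t)\qquad(y_1,\dots,y_t\in\Gamma),$$
where the $u_i$ are random 1-bounded functions and $u_i$ does not depend on $y_i$. Let $w_L(n)=\max(L-|n|,0)/L^2$ be the Fejér probability measure, and put $w_L(h)=\prod_i w_L(h_i)$.

**Lemma 5.** *Let $t\ge2$, and let $G$ be a finite abelian group.*

(a) *The class $\mathcal D_t$ is closed under products, conjugation, averages and composition with affine maps. It contains all characters, and $\mathcal D_t\subset\mathcal D_{t+1}$.*

(b) *If the $f_\omega:G\to\mathbb C$ are 1-bounded, then $x\mapsto\mathbb E_{h\in G^t}\prod_{\omega\ne0}f_\omega(x+\omega\cdot h)$ lies in $\mathcal D_t(G)$.*

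(c) *If $F\in\mathcal D_t(G)$, then $|\mathbb E fF|\le\|f\|_{U^t}$. If $F\in\mathcal D_t(\mathbb Z)$ and $f$ is supported on $[L]$, then*
$$\Big|\frac1L\sum_n f(n)F(n)\Big|^{2^t}\le(t+1)^{2^t}\sum_{h\in\mathbb Z^t}w_L(h)\frac1L\sum_n\Delta_hf(n).$$

*Proof.* Part (a) is immediate. For (b), put $x=\sum y_i$ and $h_i=k_i-y_i$. A factor with $\omega_i=1$ then does not depend on $y_i$.

For (c), $t$ applications of Cauchy–Schwarz give, for any finite set $Y$,
$$\Big|\mathbb E_{y\in Y^t}(fF)\Big(n+\sum_i y_i\Big)\Big|^{2^t}\le\mathbb E_{y^0,y^1\in Y^t}\prod_\omega\mathcal C^{|\omega|}f\Big(n+\sum_i y_i^{\omega_i}\Big).$$
For the first claim take $Y=G$. For the second take $Y=[L]$, sum over the at most $(t+1)L$ relevant $n$, and use Hölder's inequality. ∎

From now on $N\ge11$ is prime, and we identify $G=\mathbb Z/N\mathbb Z$ with $[N]$. For $F:\mathbb Z\to\mathbb C$ and $f:[N]\to\mathbb C$, define
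$$\mathcal B(F)=\max_{N^{\eta^3}\le M\le N^\eta}\ \sup_{|b|\le1}\ \frac1N\sum_{m\sim M}\Big|\sum_{n\le N/M}b(n)F(mn)\Big|,\qquad \operatorname{disc}f=\max_P\frac1N\Big|\sum_{n\in P}f(n)\Big|.$$
Here $M$ is an integer, an empty maximum is $0$, and $P$ runs over the arithmetic progressions in $[N]$. Call $f$ **$(K,\varepsilon)$-bilinear** if
$$\Big|\frac1N\sum_{n\le N}f(n)F(n)\Big|\le K\big(\mathcal B(F)^{1/2}+\varepsilon\big)\qquad\text{for all }F\in\mathcal D_s(\mathbb Z).$$
This property is preserved by sums, with the constants $K$ adding. Section 5 verifies it for $\mu$, for $\Lambda$, and for Type I sums.

**Theorem 4.** *There is an absolute constant $C$ with the following property. If $K\ge\log N$, $|f|\le K$ and $f$ is $(K,\varepsilon)$-bilinear, then*
$$\|f\|_{U^s(G)}\le K^2\,(\operatorname{disc}f+\varepsilon+1/N)^{c_s},\qquad c_s=s^{-Cs^2}.$$

## 3. Cauchy–Schwarz with sparse periodic weights

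In this section $X,M,r$ are positive integers, $r\le s$, and
$$\delta\le1/\log M,\qquad \delta^{-*}\le M\le X^{4\eta}.\tag{1}$$
Thus a product of at most $2^{s-1}$ integers $m\sim M$ is at most $X^{1/2}$. We will repeatedly use the following fact. If a nonnegative function on $\mathbb Z^r$ has a period at most $X$ in each coordinate, then its average over $[X]^r$ is within a factor $2^r$ of its mean.

The *overlap* of a family $(m_\omega)$ of positive integers is
$$\operatorname{ov}=\operatorname{lcm}_{\omega\ne\omega'}\gcd(m_\omega,m_{\omega'}).$$
For $\xi_\omega\in(\mathbb Q/\mathbb Z)^r$ we have
$$m_\omega\xi_\omega=0\text{ for all }\omega\ \text{ and }\ \sum_\omega\xi_\omega=0\quad\Longrightarrow\quad\operatorname{ov}\cdot\,\xi_\omega=0\text{ for all }\omega.\tag{2}$$
Indeed, the order of $\xi_\omega$ divides both $m_\omega$ and the least common multiple of the other moduli.

**Lemma 6.** *For each $m\sim M$, let $\nu_m:\mathbb Z^r\to[0,\infty)$ be $m$-periodic with mean at most 1. Let $g_m$ be supported on $[-X,X]^r$, with $|g_m|\le\nu_m$. Suppose that $\Phi\in\mathcal D_s(\mathbb Z^r\times\mathbb Z)$ and*
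$$\mathbb E_{m\sim M}\Big|X^{-r}\sum_xg_m(x)\Phi(x,m)\Big|\ge\delta.$$
*Then at least $\delta^*M^s$ tuples $(m,l)\in\mathbb Z\times\mathbb Z^{s-1}$ have the following properties. The numbers $m_\omega=m+\omega\cdot l$, for $\omega\in\{0,1\}^{s-1}$, all satisfy $m_\omega\sim M$. Their overlap is at most $\delta^{-*}$. Finally, there are $a_\omega\in\mathbb Z^r$ such that*
$$\Big|\sum_{x\in[X]^r}\prod_\omega\mathcal C^{|\omega|}g_{m_\omega}(x+a_\omega)\Big|>\delta^*\sum_{x\in[X]^r}\prod_\omega\nu_{m_\omega}(x+a_\omega).\tag{3}$$

Iterating Cauchy–Schwarz directly would fail, because degenerate cubes of moduli would carry almost all the mass. Instead we renormalise each cube after every step.

*Proof.* **Setup.** Put $g_m=\nu_m=0$ unless $m\sim M$, and absorb the absolute values into the $g_m$. Write $g(x,m)=g_m(x)$. Then
$$\delta X^rM\le\sum_{z_0}\mathbb E_{z_1,\dots,z_s\in[X]^r\times[M]}(g\Phi)(z_0+z_1+\dots+z_s).$$
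At most $(s+2)^{r+1}X^rM$ points $z_0$ contribute. Hence we can fix $z_0$ and 1-bounded functions $u_i(z_1,\dots,z_s)$, with $u_i$ independent of $z_i$, such that
$$\Big|\mathbb E\, g(z_0+z_1+\dots+z_s)\prod_iu_i\Big|\ge\delta^*.$$

At stage $j$, where $0\le j\le s-1$, we take two independent copies $z_i^0,z_i^1$ of $z_i=(x_i,m_i)$ for each $i\le j$. For $\omega\in\{0,1\}^j$ put
$$\mathbf z^\omega=(z_1^{\omega_1},\dots,z_j^{\omega_j},z_{j+1},\dots,z_s),$$
and let $(x_\omega,m_\omega)$ be $z_0$ plus the sum of the entries of $\mathbf z^\omega$. Let $\mathbf x$ and $\mathbf m$ collect all the $x$-variables and all the $m$-variables. Define
$$T_j(\mathbf m)=\mathbb E_{\mathbf x}\prod_\omega\mathcal C^{|\omega|}\Big(g_{m_\omega}(x_\omega)\prod_{i>j}u_i(\mathbf z^\omega)\Big),\qquad W_j(\mathbf m)=\mathbb E_{\mathbf x}\prod_\omega\nu_{m_\omega}(x_\omega).$$
Put $\delta_j=\mathbb E_{\mathbf m}|T_j|/W_j$, with $0/0=0$. The ratio $|T_j|/W_j$ is at most 1, and it vanishes unless all $m_\omega\sim M$. Since $W_0\le2^r$, we have $\delta_0\ge\delta^*$.

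**Large overlaps are rare.** We claim that, for $1\le E\le M^{1/2}$,
$$\mathbb P_{\mathbf m}(\text{all }m_\omega\sim M\text{ and }\operatorname{ov}>E)\le9^s\zeta(3/2)^{4^s}E^{-1/2}.\tag{4}$$
Every prime power dividing the overlap is at most $2M$. So an overlap exceeding $E$ has a divisor $q\in(E,2M]$. Indeed, either one of its prime powers exceeds $E$, or some product of them lies in $(E,E^2]$.

Assign each prime power exactly dividing $q$ to a pair $\omega\ne\omega'$ for which it divides both $m_\omega$ and $m_{\omega'}$. There are at most $\tau_{4^s}(q)$ assignments. Each confines $\mathbf m$ to a proportion $q^{-2}$ of the classes modulo $q$, because each of $m_\omega,m_{\omega'}$ involves a variable that the other does not. Each of the at most $2s$ variables lies in a given class with probability at most $3/q$. The probability in (4) is therefore at most $9^s\sum_{q>E}\tau_{4^s}(q)q^{-2}$, which proves the claim.

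**Small overlaps give flat marginals.** Let $y$ collect the $x$-variables other than $x_{j+1}$, and put $\rho_{\mathbf m}(y)=\mathbb E_{x_{j+1}}\prod_\omega\nu_{m_\omega}(x_\omega)$. This is within a factor $2^r$ of the corresponding mean over a full period. By Fourier expansion and (2), that mean depends only on the differences $x_i^1-x_i^0$, $i\le j$, modulo the overlap.

Suppose that $\operatorname{ov}\le E$. Each possible tuple of residues then has probability at least $(2E)^{-rj}$. Since $W_j=\mathbb E_y\rho_{\mathbf m}$, it follows that
$$\max_y\rho_{\mathbf m}(y)\le4^r(2E)^{rj}W_j(\mathbf m).\tag{5}$$

**Iteration.** Choose $E=\exp(s^{O(s)})\delta_j^{-2}$ so that the bound in (4) is at most $\delta_j/2$. Then $\mathbb E_{\mathbf m}\kappa(\mathbf m)T_j(\mathbf m)\ge\delta_j/2$ for some $\kappa$ that is supported on $\{\operatorname{ov}\le E,\ W_j>0\}$ and satisfies $|\kappa|\le1/W_j$.

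The factors $u_{j+1}$ do not depend on $z_{j+1}$. Cauchy–Schwarz in all the other variables removes them and duplicates $z_{j+1}$, giving
$$\delta_j^2/4\le\mathbb E_{\mathbf m}\,\kappa(\mathbf m^0)\overline{\kappa(\mathbf m^1)}\,T_{j+1}(\mathbf m).$$
Here $\mathbf m^0,\mathbf m^1$ are the two stage-$j$ tuples inside the stage-$(j+1)$ tuple $\mathbf m$. On the support of this average, (5) gives
$$W_{j+1}(\mathbf m)=\mathbb E_y\rho_{\mathbf m^0}(y)\rho_{\mathbf m^1}(y)\le4^r(2E)^{rj}W_j(\mathbf m^0)W_j(\mathbf m^1).$$
Hence
$$\delta_{j+1}\ge4^{-r-1}(2E)^{-rj}\delta_j^2\ge\big(\exp(-s^{O(s)})\,\delta_j\big)^{O(s^2)}.$$
There are fewer than $s$ steps, so every $\delta_j\ge\delta^*$. By (1), the condition $E\le M^{1/2}$ holds at each step.

Using (4) once more, a proportion at least $\delta^*$ of the final tuples $\mathbf m$ have $\operatorname{ov}\le\delta^{-*}$ and $|T_{s-1}|>\delta^*W_{s-1}$. The remaining factors $u_s$ do not depend on $x_s$, so some choice of $y$ gives (3). Finally, the map $\mathbf m\mapsto(m,l)$ is at most $M^{s-1}$-to-one. ∎

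For $Q\ge1$ and $x\in\mathbb Z^r$, put
$$\gamma_m(x)=m^r1_{m\mid x}-\sum_{\substack{\xi\in(\mathbb Q/\mathbb Z)^r\\ m\xi=0,\ \operatorname{ord}\xi\le Q}}e(\xi\cdot x).$$

**Lemma 7.** *There is $Q\le\delta^{-*}$ such that, for all $\Phi\in\mathcal D_s(\mathbb Z^r)$, all boxes $J_m\subset[-X,X]^r$ and all $b_m\in\mathbb Z^r$,*
$$\mathbb E_{m\sim M}\Big|X^{-r}\sum_{x\in J_m}\Phi(x)\gamma_m(x-b_m)\Big|\le\delta.$$

*Proof.* The function $\gamma_m$ is the sum of the characters whose order $d$ divides $m$ and exceeds $Q$. The characters of order $d$ sum to $\sum_{d'\mid d}\mu(d/d')d'^r1_{d'\mid x}$. Hence $|\gamma_m|$ has mean at most $\tau_3(m)$.

Put $\nu_m(x)=|\gamma_m(x-b_m)|/\tau_3(m)$ and $g_m(x)=1_{J_m}(x)\gamma_m(x-b_m)/\tau_3(m)$. The numbers $Z_m=|X^{-r}\sum g_m\Phi|$ are at most $6^r$, and $\mathbb E\tau_3(m)^2\ll\log^8M$. So if the conclusion fails, Cauchy–Schwarz gives $\mathbb EZ_m\ge\delta^*$.

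Lemma 6 now gives a cube satisfying (3), with a bound on its overlap that does not depend on $Q$. Take $Q$ to be that bound. By (2), any product of translates of the $\mathcal C^{|\omega|}\gamma_{m_\omega}$ has mean zero. It also has a period $P\le X^{1/2}$.

The left side of (3) sums such a product over a box. Complete period cubes cancel, and at most $r(2X/P)^{r-1}$ period cubes cover the rest. The sum on the right includes at least $(X/2P)^r$ complete period cubes. Thus $\delta^*<r4^rX^{-1/2}$, contradicting (1). ∎

**Lemma 8.** *Suppose that (1) holds with $L$ in place of $X$. Let $\Phi\in\mathcal D_s(\mathbb Z^2)$, let $I\subset[-L,L]$ be an interval, and suppose that*
$$\mathbb E_{m\sim M}\Big|\frac1L\sum_{n\in I}e(\alpha n)\Phi(mn,m)\Big|\ge\delta.$$
*Then $\|q\alpha\|\le\delta^{-*}/L$ for some positive integer $q\le\delta^{-*}$.*

*Proof.* Apply Lemma 6 with $X=2ML$, $\nu_m=m1_{m\mid x}$ and $g_m=\nu_m1_I(x/m)e(\alpha x/m)$.

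Consider a cube that it produces. The right side of (3) is supported on one class modulo $P=\operatorname{lcm}(m_\omega)$. The left side is a geometric series with ratio $e(\alpha P\sum_\omega(-1)^{|\omega|}/m_\omega)$. Hence $\|\alpha P\sum_\omega(-1)^{|\omega|}/m_\omega\|\le\delta^{-*}P/X$. Multiplying by the integer $P^{-1}\prod m_\omega$ gives
$$\|\alpha V(m,l)\|\le\epsilon:=\delta^{-*}M^D/L,\qquad V=\sum_\omega(-1)^{|\omega|}\prod_{\omega'\ne\omega}m_{\omega'},$$
where $D=2^{s-1}-1$. The polynomial $V$ is homogeneous of degree $D$. Since $\sum_j(-1)^j\binom{s-1}j/(j+1)=1/s$, the value
$$v:=V(1,\dots,1)=\frac1s\prod_\omega(1+|\omega|)$$
is a positive integer, and it is at most $\delta^{-*}$.

The tuples $(m,l)$ lie on at most $(3M)^{s-1}$ lines in the direction $(1,\dots,1)$. Restrict $V$ to the most popular line. We obtain $U\in\mathbb Z[m]$ of degree $D$ and leading coefficient $v$, and a set $S\subset(M,2M]$ of size at least $\delta^*M$ on which $\|\alpha U(m)\|\le\epsilon$. For distinct $n_0,\dots,n_D$, Lagrange interpolation gives
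$$v=\sum_i\frac{U(n_i)}{\prod_{j\ne i}(n_i-n_j)}.\tag{6}$$

First choose the $n_i\in S$ inside an interval of length $\delta^{-*}$, and put $q=v\prod_{i<j}|n_i-n_j|\le\delta^{-*}$. Clearing denominators in (6) shows that $q\alpha\equiv\beta\pmod1$ with $|\beta|\le\delta^{-*}\epsilon$. For $m\in S$ we have $|\beta U(m)|\le\delta^{-*}M^{2D}/L<1/2$, and therefore
$$|\beta U(m)|=\|q\alpha U(m)\|\le q\epsilon.$$
Now choose new points $n_i\in S$ that are mutually at least $\delta^*M$ apart. Then (6) gives $|\beta|\le\delta^{-*}\epsilon M^{-D}\le\delta^{-*}/L$. ∎

## 4. Proof of Theorem 4

**Proposition 9.** *Let $f$ be 1-bounded and $(1,\varepsilon)$-bilinear. Suppose that $\delta\le1/\log N$ and $\varepsilon+1/N\le\delta^*$.*

(a) *If $2\le t<s$ and $\|f\|_{U^{t+1}}\ge\delta$, then $\|f\|_{U^t}\ge\delta^*$.*

(b) *If $\|f\|_{U^2}\ge\delta$, then $\operatorname{disc}f\ge\delta^*$.*

*Proof of (a).* We regard functions on $G$ as periodic functions on $\mathbb Z$. For $z\in G$ put $f_z(x)=f(x)\overline{f(x+z)}$, and define
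$$H_z(x)=\mathbb E_{h\in G^t}\prod_{\omega\ne0}\mathcal C^{|\omega|}f_z(x+\omega\cdot h),\qquad D(x)=\mathbb E_z\overline{f(x+z)}H_z(x).$$
By Lemma 5(b), $H_z\in\mathcal D_t(G)$ and $D\in\mathcal D_{t+1}(G)$. Also $\mathbb EfD=\|f\|_{U^{t+1}}^{2^{t+1}}$, so $\mathbb E|D|^2\ge\delta^*$. Define
$$A(k)=\mathbb E_{x\in G}\Delta_kD(x)\qquad(k\in\mathbb Z^t).$$
By Lemma 5(a), $A\in\mathcal D_s(\mathbb Z^t)$.

**Step 1: many dilates of $A$ correlate with one function.** Expanding one factor $D$ gives
$$\mathbb E|D|^2=\mathbb EfF,\qquad F(x)=\mathbb E_zD(x-z)\overline{H_z(x-z)}.$$
By Lemma 5(b), applied to the cube with directions $(h,-z)$, we have $F\in\mathcal D_{t+1}(G)$. Bilinearity gives $\mathcal B(F)\ge\delta^*$. So there are $M\in[N^{\eta^3},N^\eta]$ and a 1-bounded $b$ supported on $[L]$, where $L=\lfloor N/M\rfloor$, such that
$$\mathbb E_{m\sim M}\mathbb E_z\Big|\frac1L\sum_nb(n)D(mn-z)\overline{H_z(mn-z)}\Big|\ge\delta^*.$$
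Remove $H_z$ by Lemma 5(c) and Hölder's inequality, and then perform the average over $z$. With $A_b(h)=L^{-1}\sum_n\Delta_hb(n)$, we obtain
$$\mathbb E_{m\sim M}\sum_{h\in\mathbb Z^t}w_L(h)A_b(h)A(mh)\ge\delta^*.\tag{7}$$

**Step 2: replacing $A_b$ by one major arc phase.** Write $h=(h',n)$. As a function of $n$, $A_b(h',n)$ is the normalised autocorrelation of $\Delta_{h'}b$. It therefore equals $\int e(\alpha n)\,d\sigma_{h'}(\alpha)$ for a positive measure $\sigma_{h'}$ of mass at most 1. Put
$$S(h',\alpha)=\mathbb E_m\sum_nw_L(n)e(\alpha n)A(mh',mn)=\mathbb E_m\mathbb E_x\big|\mathbb E_{y\in[L]}e(-\alpha y)\Delta_{mh'}D(x+my)\big|^2.$$
Thus $0\le S\le1$. By (7), for a set of $h'$ of $w_L$-measure at least $\delta^*$, there is $\alpha(h')$ with $S(h',\alpha(h'))\ge\delta^*$.

We have $w_L(n)=\mathbb E_{j\in[L]}L^{-1}1_{|n|<j}$, and the function $(x,m)\mapsto A(mh',x)$ lies in $\mathcal D_s(\mathbb Z^2)$. So Lemma 8 places each $\alpha(h')$ within $\delta^{-*}/L$ of a rational with denominator at most $\delta^{-*}$.

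Since $S$ is $2\pi L$-Lipschitz in $\alpha$, we may round the $\alpha(h')$ to a set of at most $\delta^{-*}$ values and take the most popular one. As $S\ge0$, we may then restore all the other $h'$. We obtain a single $\alpha=a/q+O(\delta^{-*}/L)$, with $q\le\delta^{-*}$, for which
$$\mathbb E_m\sum_hw_L(h)e(\alpha h_t)A(mh)\ge\delta^*.$$

**Step 3: removing the dilation.** Split $h$ into classes modulo $q$ and sum by parts in each coordinate. This gives a box $J\subset[-L,L]^t$ and a point $h_0\in\mathbb Z^t$ with
$$\mathbb E_m\Big|L^{-t}\sum_{h\in J,\ h\equiv h_0\ (q)}A(mh)\Big|\ge\delta^*.$$
The points $mh$ are exactly the points of a box in $[-2N,2N]^t$ that are congruent to $mh_0$ modulo $mq$.

Apply Lemma 7 with $r=t$, $X=2N$, with $qM$ in place of $M$, and with a sufficiently small $\delta^*$ in place of $\delta$. Use empty boxes for moduli not divisible by $q$. At most $Q^{t+1}\le\delta^{-*}$ frequencies have order at most $Q$. Hence there are a frequency $\xi$ and a box $J'\subset[-2N,2N]^t$ with
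$$\Big|\sum_{k\in J'}A(k)e(\xi\cdot k)\Big|\ge\delta^*N^t.$$

**Step 4: conclusion.** The Fourier coefficients of the periodisation of $1_{J'}(k)e(\xi\cdot k)$ on $G^t$ have $\ell^1$ norm $O(\log N)^t\le\delta^{-*}$. So there is $\xi'\in(\frac1N\mathbb Z)^t$ with
$$|\mathbb E_{x\in G,\,k\in G^t}\Delta_kD(x)e(\xi'\cdot k)|\ge\delta^*.$$
Write $e(\xi_i'k_i)=e(\xi_i'(x+k_i))e(-\xi_i'x)$. This absorbs the phase into the vertices with $|\omega|\le1$. Since $t\ge2$, one vertex is unchanged, and the Gowers–Cauchy–Schwarz inequality gives $\|D\|_{U^t}\ge\delta^*$.

By Lemma 5(b), $\|D\|_{U^t}^{2^t}=\mathbb EDH$ for some $H\in\mathcal D_t(G)$. Since $H_zH\in\mathcal D_t(G)$, Lemma 5(c) gives
$$\delta^*\le\mathbb EDH\le\mathbb E_z\big|\mathbb E_x\overline{f(x+z)}H_z(x)H(x)\big|\le\|f\|_{U^t}.$$

*Proof of (b).* Some $\alpha$ satisfies $|\mathbb E_{n\le N}f(n)e(\alpha n)|\ge\delta^2$, and so $\mathcal B(e(\alpha\,\cdot))\ge\delta^4/4$. Take $R=\delta^{-*}$, and choose a reduced fraction $a/q$ with $q\le N/R$ and $|q\alpha-a|\le R/N$. Vinogradov's bilinear estimate [IK, Ch. 13] gives
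$$\mathcal B(e(\alpha\,\cdot))\ll(1/q+N^{-\eta^3}+q/N)^{1/2}\log N.$$
This forces $q\le R$. Splitting into classes modulo $q$ and summing by parts gives $\delta^2\ll R\operatorname{disc}f$. ∎

*Proof of Theorem 4.* Put $\delta=\|f\|_{U^s}/K^2\le1/\log N$, which we may assume is positive. Apply Proposition 9 to $f/K$, using part (a) $s-2$ times and then part (b). If its hypothesis fails at some step, then $\varepsilon+1/N\ge\delta^{s^{O(s^2)}}$. Otherwise $\operatorname{disc}f\ge\delta^{s^{O(s^2)}}$. ∎

## 5. Examples of bilinear functions

Let $C$ be a large absolute constant. Assume that $\log N\ge s^{2Cs}$, and put
$$\varepsilon_0=N^{-s^{-Cs}}\le\exp(-\sqrt{\log N}).$$
We abbreviate "$((\log N)^{O(4^s)},\varepsilon_0)$-bilinear" to *bilinear*. Call a sequence *moderate* if it is bounded by $(\log N)^{O(1)}\tau_{O(2^s)}$. Such a sequence has mean square at most $(\log N)^{O(4^s)}$ on every $[x]$ with $x\le N$.

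We separate variables by [IK, Lemma 13.11]. It states that, for $u\ge1$, there is a function $h$ with $\int|h|\le\log6u$ such that
$$1_{n\le u}=\int_{\mathbb R}h(y)n^{iy}\,dy\qquad\text{for all integers }n\ge1.\tag{8}$$

**Proposition 10.** *The restrictions to $[N]$ of the following functions are bilinear.*

(a) *$\alpha*\beta$, where $\beta$ is moderate and $\alpha$ is 1-bounded and supported on $m\sim M$, with $N^{\eta^3}\le M\le N^\eta$.*

(b) *$\alpha*(\chi1_I)$, where $\alpha$ is moderate and supported on $[N^{1-\eta/4}]$, $I$ is an interval, and $\chi$ is a fixed Dirichlet character, possibly trivial. Constants may depend on $\chi$.*

(c) *$\mu$ and $\Lambda$.*

*Moreover:*

(d) *If $f$ is $(K,\varepsilon)$-bilinear, $(a,W)=1$ and $v:[N]\to[0,1]$ is monotone, then $fv1_{a\bmod W}$ is $(O(K\log N),\varepsilon)$-bilinear.*

*Proof.* (a) Remove the condition $mn\le N$ by (8). Then split $\beta$ according to whether $|\beta|\le T$. The correlation with $F$ is at most $(\log N)^{O(4^s)}(T\mathcal B(F)+1/T)$. Optimise $T$.

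(b) We insert a small prime factor, in the spirit of the Daboussi–Kátai argument. Let $F\in\mathcal D_s(\mathbb Z)$. For $d$ in the support of $\alpha$, the function $\Phi(n)=\chi(n)F(dn)$ is a bounded multiple of an element of $\mathcal D_s(\mathbb Z)$.

Apply Lemma 7 with $X=\lfloor N/d\rfloor$, $M=\lceil N^{\eta^3}\rceil$ and $\delta=\varepsilon_0$. A prime $p\sim M$ exceeds $Q$, so $\gamma_p(x)=p1_{p\mid x}-1$. Averaging over these primes gives
$$\sum_{n\in I\cap[X]}\Phi(n)=\mathbb E_{p\sim M}\ p\sum_{pn\in I\cap[X]}\Phi(pn)+O(\varepsilon_0X\log N).$$
Multiply by $\alpha(d)$, sum over $d$, and separate $1_I(pn)$ by (8). The main term becomes a combination, of total weight $O(\log^2N)$, of sums as in (a), with $m=p$ and $\beta=\alpha*(\chi(n)n^{iy})$.

(c) Put $J=1/\eta$ and $\mu_0=\mu1_{[N^\eta]}$. Heath-Brown's identity [IK, Ch. 13] states that, on $[N]$,
$$\mu=\sum_{j=1}^J(-1)^{j-1}\binom Jj\underbrace{\mu_0*\dots*\mu_0}_{j}*\underbrace{1*\dots*1}_{j-1}.$$
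Also $\Lambda=\mu*\log$. Split every variable dyadically, obtaining $(\log N)^{O(J)}$ pieces.

If every variable in a piece is at most $2N^{\eta/4}$, then the piece is supported on $[4^JN^{1/2}]$ and is negligible. Otherwise some variable runs over $m\sim M$ with $M\ge N^{\eta/4}$. If its coefficient is $\mu_0$, use (a). If its coefficient is $1$ or $\log$, use (b), writing $\log m=\int_1^N1_{m>u}\,du/u$.

(d) It suffices to treat $v=1_{[u]}$. By Fourier inversion, $1_{[u]}1_{a\bmod W}$ is $O(\log N)$ times an element of $\mathcal D_2(\mathbb Z)$. Multiplying $F$ by a 1-bounded completely multiplicative function does not increase $\mathcal B(F)$. So (8) and expansion into Dirichlet characters give $\mathcal B(1_{[u]}1_{a\bmod W}F)\ll\mathcal B(F)\log N$. The claim now follows from the definition. ∎

## 6. Power savings

We need the generalised von Neumann inequality. Let $\psi_1,\dots,\psi_t$ have pairwise linearly independent linear parts $\dot\psi_i$ modulo $N$. Let the $f_i:G\to\mathbb C$ be 1-bounded, and let $\xi\in(\frac1N\mathbb Z)^d$. Then, for every $j$,
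$$\Big|\mathbb E_{\mathbf n\in G^d}\,e(\xi\cdot\mathbf n)\prod_if_i(\psi_i(\mathbf n))\Big|\le\|f_j\|_{U^t}.\tag{9}$$
To see this, choose $v_1,\dots,v_t\in G^d$ with $\dot\psi_j(v_i)=1$ for all $i$, and $\dot\psi_i(v_i)=0$ for $i\ne j$. Substitute $\mathbf n=\mathbf n_0+\sum y_iv_i$ with $\psi_j(\mathbf n_0)=0$. The average becomes $\mathbb Ef_jF$ with $F\in\mathcal D_t(G)$, and Lemma 5(c) applies.

In the rest of this section constants may depend on all fixed parameters, and $N$ is a prime comparable to a large constant multiple of $X$. In the setting of Theorem 2,
$$\Big|\sum_{\mathbf n\in\Omega}\prod_if_i(\psi_i(\mathbf n))\Big|\ll N^d\|f_j\|_{U^t}^{1/(d+1)}.\tag{10}$$
Indeed, convolve $1_\Omega$ with the uniform measure on a cube of side $\lceil\rho N\rceil$. By convexity this changes the sum by $O(\rho N^d)$. By Parseval, the Fourier coefficients of the new cutoff have $\ell^1$ norm at most $\rho^{-d/2}$. Apply (9) and take $\rho=\|f_j\|_{U^t}^{1/(d+1)}$.

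**Proof of Theorem 2.** Under (Z), the standard contour integration arguments give, uniformly for $x,q\le N$,
$$\sum_{\substack{n\le x\\ n\equiv a\ (q)}}\Lambda(n)=\frac{x1_{(a,q)=1}}{\varphi(q)}+O(N^{\theta+o(1)}),\qquad\sum_{\substack{n\le x\\ n\equiv a\ (q)}}\mu(n)\ll N^{\theta+o(1)}.$$
The claim about $\mu$ follows by applying Theorem 4 and Proposition 10 to $\mu1_{[X]}$.

Now take $s=t$ and $Q=N^{(1-\theta)/(10t)}$. We use Heath-Brown's approximant
$$\Lambda_Q=\sum_{q\le Q}\mu^2(q)\,b_q,\qquad b_q(n)=\prod_{p\mid q}\Big(\frac p{p-1}1_{p\nmid n}-1\Big).$$
Expanding the product gives $\Lambda_Q=\alpha*1$, where $\alpha$ is supported on $[Q]$ and
$$|\alpha(m)|\le m\sum_{q\le Q,\ m\mid q}1/\varphi(q)\ll\log^2N.$$
Thus $\Lambda-\Lambda_Q$ is bilinear and bounded by $N^{o(1)}$.

On a class $a$ modulo $q\le Q$, the function $b_{q'}$ has mean zero unless $q'\mid q$. So $\Lambda_Q$ has mean $1_{(a,q)=1}q/\varphi(q)$ on this class, and its partial sums have error $O(Q^2)$. Progressions with difference greater than $Q$ have $O(N/Q)$ terms. Hence $\operatorname{disc}(\Lambda-\Lambda_Q)\le N^{o(1)}/Q$. By Theorem 4 and (10), we may replace each $\Lambda$ by $\Lambda_Q$ at a cost of $O(X^{d-c})$.

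By periodicity,
$$\sum_{\mathbf n\in\Omega}\prod_i\Lambda_Q(\psi_i(\mathbf n))=\operatorname{vol}(\Omega)\sum_{\substack{q_1,\dots,q_t\le Q\\\text{squarefree}}}\mathbb E\prod_ib_{q_i}(\psi_i)+O(Q^{2t}X^{d-1}).$$
Each mean factors over the primes dividing $q=\operatorname{lcm}(q_i)$. Every local factor is bounded by 1. For large $p$ it vanishes if $p$ divides exactly one $q_i$, and it is $O(p^{-2})$ otherwise, by pairwise independence. So the terms with a given $q$ contribute at most $q^{-2+o(1)}$. Removing the restrictions $q_i\le Q$ therefore changes the inner sum by at most $Q^{-1+o(1)}$, and the complete sum is $\prod_p\beta_p$. ∎

**Proof of Theorem 3.** Let $\chi$ have modulus $\Delta$, and call the sum $S(X)$. Take $s=k$ and $X^{1/(20k)}\le Q\le X^{1/(10k)}$. For $n>Q^2$ we have $r=r^\sharp+f$, where
$$r^\sharp(n)=\sum_{u\mid n,\ u\le Q}\big(\chi(u)+\chi(n/u)\big),\qquad f(n)=\sum_{uv=n,\ u,v>Q}\chi(u).$$
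Splitting at $u=\sqrt N$ shows that $f$ is bilinear, by Proposition 10(b).

The function $\chi(u)1_{uv\equiv a\ (q)}$ has mean zero over pairs $(u,v)$ modulo $q\Delta$. Indeed, the substitution $(u,v)\mapsto(\lambda u,\lambda^{-1}v)$, for a unit $\lambda$ with $\chi(\lambda)=-1$, changes its sign.

For $x\le N$, the region $\{u,v>Q,\ uv\le x\}$ has perimeter $O(N/Q)$. Tiling it by squares of side $q\Delta$ shows that $f$ sums to $O(qN/Q)$ on any progression of difference $q\le Q^{1/2}$. Using the trivial bound for larger $q$, we get $\operatorname{disc}f\le N^{o(1)}Q^{-1/2}$.

By Theorem 4 and (10), we may therefore replace $r$ by $r^\sharp$. The latter is a sum of at most $2Q$ bounded functions, each with period $O(Q)$. Hence
$$S(X)=C(Q)X^2+O(X^{2-c}),$$
where $C(Q)$ does not depend on $X$. If $X\le X'\le X^2$, then $Q=X^{1/(10k)}$ is admissible for both $X$ and $X'$. Thus $S(X')/X'^2-S(X)/X^2\ll X^{-c}$. Summing this estimate along $X,X^2,X^4,\dots$ shows that $S(X)/X^2$ converges, with error $O(X^{-c})$. ∎

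## 7. Proof of Theorem 1

For part 1 let $\mathbb H=\mathbb Q$. For part 2 let $\mathbb H$ be the narrow Hilbert class field of $\mathbb K$. Constants may depend on $\mathbb H$, but not on $k$.

By class field theory, the norm to $\mathbb K$ of any nonzero integral ideal of $\mathbb H$ has a totally positive generator. Its absolute norm therefore lies in $\mathrm N(\mathcal O_{\mathbb K})$. The lattice spanned by the $\omega_i$ contains a positive integer multiple of $\mathcal O_{\mathbb K}$, so the form represents a fixed dilate of $\mathrm N(\mathcal O_{\mathbb K})$. For part 2 it thus suffices to find a progression of ideal norms from $\mathbb H$.

Put $s=k$ and $\gamma=k^{-C_1k^2}$, with $C_1$ large. Choose a prime $N$ such that $\ell=\sqrt{\log N}$ lies in $[\gamma^{-10},2\gamma^{-10}]$. We will find a progression in $[N]$.

### The exceptional zero

Let $\Lambda_{\mathbb H}(n)$ be the Dirichlet coefficients of $-\zeta_{\mathbb H}'/\zeta_{\mathbb H}$. Let $\mathcal X$ be the finite group of primitive Dirichlet characters whose composition with the norm from $\mathbb H$ is trivial. Let $q_0$ be the least common multiple of their conductors.

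We use the classical zero-free region, Landau–Page theorem and explicit formula for Hecke $L$-functions ([IK, Ch. 5], [We, §1]), truncated at height $e^\ell$. They give the following, for primitive $\chi$ of conductor at most $e^\ell$ and for $N^{\eta/2}\le x\le N$:
$$\sum_{n\le x}\Lambda_{\mathbb H}(n)\chi(n)=x1_{\chi\in\mathcal X}-\frac{x^\beta}\beta1_{\chi\in\chi_1\mathcal X}+O(xe^{-c\eta\ell}).$$
The second term may be absent. If it is present, then $1/2<\beta<1$, $\chi_1\notin\mathcal X$ and $\chi_1^2\in\mathcal X$, and these data do not depend on $\chi$ or $x$. We distinguish two cases.

- **Case A:** there is no exceptional character of conductor at most $q_0e^{\gamma^2\ell}$. Put $W=q_0$, $a=1$, $v=1$ and $R=e^{\gamma^2\ell}$.
- **Case B:** we can take $\chi_1$ of conductor $q_1\le q_0e^{\gamma^2\ell}$. Put $W=q_0q_1$, $v(n)=(1+n^{\beta-1})^{-1}$ and $R=e^{\gamma\ell}$. Choose a unit $a$ modulo $W$ with $\chi_1(a)=-1$ and $\chi(a)=1$ for all $\chi\in\mathcal X$.

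Put $K=R^{2\gamma}$. In both cases $W(\log N)^{O(4^k)}\le K$ and $e^{-c\eta\ell}\le R^{-2}$.

### The weight

Let $\lambda$ be the restriction of $|\mathcal X|^{-1}v\Lambda_{\mathbb H}1_{a\bmod W}$ to the primes. Suppose that $W\mid q$, $q\le RW$, $b\equiv a\pmod W$ and $N^\eta/2\le x\le N$. Orthogonality of characters and partial summation give
$$\sum_{n\le x,\ n\equiv b\ (q)}\lambda(n)=\frac{x1_{(b,q)=1}}{\varphi(q)}+O(xe^{-c\eta\ell}).$$

For part 1 put $g=\lambda$ and $a'=a$. For part 2 put $a'=a^2$, $M=\lfloor N^\eta\rfloor$ and
$$g=Z^{-1}(\lambda1_{(M,2M]})*\lambda,\qquad Z=\sum_{m\sim M}\lambda(m)/m\gg1/W.$$
Then $g$ is supported on primes in part 1, and on ideal norms from $\mathbb H$ in part 2. It satisfies $0\le g\ll W\log^2N$ on $[N]$, and $g/W$ is bilinear by Proposition 10. For $q$ as above, $b\equiv a'\pmod W$ and $x\le N$, we have
$$\sum_{n\le x,\ n\equiv b\ (q)}g(n)=\frac{x1_{(b,q)=1}}{\varphi(q)}+O(Ne^{-c\eta\ell}).\tag{11}$$
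This is trivial for $x\le N^{1/2}$. For larger $x$ in part 2, sum the previous estimate over the primes $m\sim M$, all of which are coprime to $q$.

### The model

We compare $g$ with Cramér's model, as in [TT]. Let $P=\prod_{p\le e^\ell}p$, and put
$$\nu(n)=\frac P{\varphi(P)}1_{(n,P)=1}1_{n\equiv a'\ (W)}\ll\ell.$$

We use Brun's pure sieve with $j=\lfloor\ell/10\rfloor$. Truncate $1_{(n,P)=1}=\sum_{u\mid(n,P)}\mu(u)$ to those $u$ with fewer than $j$ prime factors. The error is at most the number of $u\mid(n,P)$ with exactly $j$ prime factors. All these $u$ are at most $N^{1/10}$. Moreover, the sum of $\tau_k(u)/u$ over $u\mid P$ with at least $j$ prime factors is at most
$$e^{-j}\prod_{p\mid P}(1+ek/p)\le e^{-\ell/11}.$$
It follows that $\nu$ also satisfies (11). By Proposition 10(b) and (d), it also follows that $\nu$ is $((\log N)^{O(4^k)},1/R)$-bilinear.

Now apply the same sieve to $\prod_{i<k}(n+id)$, over $n\in[N/4]$ and $d\in[N/(4k)]$ with $n\equiv a'$ and $d\equiv0\pmod W$. No prime factor of $W$ divides this product. Any other prime $p$ divides it for a proportion at most $\min(k/p,\,1-p^{-2})$ of the pairs modulo $p$. The sifted density is therefore at least
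$$\prod_{p\le2k}p^{-2}\prod_{2k<p\le e^\ell}(1-k/p)\ge\ell^{-O(k)}.$$
The truncation changes this density by $O(e^{-\ell/11})$, and the lattice point errors total $O(N^{3/2})$. Writing $\nu'=\nu1_{[N/2]}$, we conclude that
$$\mathbb E_{n,d\in G}\prod_{i<k}\nu'(n+id)\ge W^{-2}\ell^{-O(k)}\ge K^{-2}.\tag{12}$$

### Comparison

Put $g'=g1_{[N/2]}$ and $f=g'-\nu'$. Then $|f|\le K$, and $f$ is $(K,1/R)$-bilinear.

We also have $\operatorname{disc}f\le2K/R$. For a progression of difference greater than $R$, this is the trivial bound. For a progression of difference at most $R$, intersect it with the class $a'$ modulo $W$ and use (11) for both $g$ and $\nu$.

If $C_1$ is large enough, then $\gamma\le c_k/(100k)$, and Theorem 4 gives
$$\|f\|_{U^k}\le K^2(4K/R)^{c_k}\le R^{-c_k/2}.$$
By (9), (12) and telescoping,
$$\mathbb E_{n,d\in G}\prod_{i<k}g'(n+id)\ge K^{-2}-kK^{k-1}R^{-c_k/2}\ge\tfrac12K^{-2}.$$
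The terms with $d=0$ contribute at most $K^k/N<\frac12K^{-2}$. So the support of $g'$ contains a nonconstant $k$-term progression modulo $N$. Its terms lie in $[N/2]$, so its second differences vanish in $\mathbb Z$, and it is a progression of integers.

Finally, $\log N\le4\gamma^{-20}=k^{O(k^2)}$. ∎

## References

- [BB] R. de la Bretèche, T. D. Browning, *Binary linear forms as sums of two squares*, Compos. Math. 144 (2008).
- [BNS] L. Babai, N. Nisan, M. Szegedy, *Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs*, J. Comput. System Sci. 45 (1992).
- [CFZ] D. Conlon, J. Fox, Y. Zhao, *The Green–Tao theorem: an exposition*, EMS Surv. Math. Sci. 1 (2014).
- [EF] C. Elsholtz, C. Frei, *Arithmetic progressions in binary quadratic forms and norm forms*, arXiv:1810.11251.
- [FH] N. Frantzikinakis, B. Host, *Higher order Fourier analysis of multiplicative functions and applications*, arXiv:1403.0945.
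- [GT1] B. Green, T. Tao, *The primes contain arbitrarily long arithmetic progressions*, Ann. of Math. 167 (2008).
- [GT2] B. Green, T. Tao, *A bound for progressions of length k in the primes*, people.maths.ox.ac.uk/greenbj/papers/back-of-an-envelope.pdf.
- [GT3] B. Green, T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).
- [GT4] B. Green, T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012).
- [GTZ] B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012).
- [HB] D. R. Heath-Brown, *Linear relations amongst sums of two squares*, London Math. Soc. Lecture Note Ser. 303 (2003).
- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [Le] J. Leng, *Efficient equidistribution of nilsequences*, arXiv preprint.
- [LSS] J. Leng, A. Sah, M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*, arXiv preprint.
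- [Man] F. Manners, *True complexity and iterated Cauchy–Schwarz*, arXiv preprint.
- [Mat] L. Matthiesen, *Correlations of representation functions of binary quadratic forms*, Acta Arith. 158 (2013); see also arXiv:1106.4690.
- [MTW] L. Matthiesen, J. Teräväinen, M. Wang, *Quantitative asymptotics for polynomial patterns in the primes*, arXiv preprint.
- [O] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$*, preprint, September 2026, github.com/openai/math.
- [PP] S. Peluse, S. Prendiville, *Quantitative bounds in the nonlinear Roth theorem*, arXiv:1903.02592.
- [Te] J. Teräväinen, *Quantitative Gowers uniformity of the primes in intervals of length $X^{5/8+\varepsilon}$*, arXiv:2610.03707.
- [TT] T. Tao, J. Teräväinen, *Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions*, J. Eur. Math. Soc.
- [We] A. Weiss, *The least prime ideal*, J. Reine Angew. Math. 338 (1983).
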